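\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Smooth Realization of Cascades]{Infinitely Renormalizable Maps of the Disk: Smooth Realization of Cascades}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Surgery on nested periodic disks produces maps of the two-dimensional disk with a prescribed cascade of periodic orbits. When the ratios of consecutive periods are bounded, the classical construction stops short of class $C^3$. We show that this threshold has no topological cause.

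For every sequence of integers $q_n\ge2$ we construct a $C^\infty$ diffeomorphism of the disk with zero topological entropy whose set of periods is exactly
$$\{1,\ q_0,\ q_0q_1,\ q_0q_1q_2,\ \ldots\}.$$

We also prove that every cascade built from finitely many braids is realized by a $C^\infty$ area-preserving diffeomorphism. In particular, a smooth area-preserving map can have a complete period doubling or period tripling cascade and no horseshoe. The period doubling Cantor sets of such maps are not rigid.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cascades of periodic orbits, in which each orbit winds around the previous one, are the basic structure at the boundary of chaos in low dimensions. For an interval map with zero entropy all periods are powers of two \cite{BF,Mi}. For orientation-preserving diffeomorphisms of the disk, zero entropy still forces periodic orbits to be arranged as satellites of one another \cite{GvST1}, but a satellite may have any relative period $q\ge2$. The problem of which infinite cascades are compatible with a given smoothness goes back to \cite{BF,FY,GT,GST}.

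The classical examples are obtained by surgery. Bowen and Franks \cite{BF} built a $C^1$ period doubling cascade in this way, and Franks and Young \cite{FY} a $C^2$ one. At each step a fixed diffeomorphism is spread over a cycle of $N$ round disks of radius $s$, at a cost of order $s^{1-r}/N$ in the $C^r$ norm. Since $Ns^2$ is bounded, the process does not converge for $r\ge3$; see \cite{Ga,Su} for obstructions of this kind, and \cite{Mo} for an exposition. One can reach $C^\infty$ by letting the relative periods grow fast enough. Gambaudo and Tresser \cite{GT} obtained any finite smoothness by raising the dimension of the disk.

Smooth planar examples of bounded type come from a different source, namely fixed points of renormalization. This gives dissipative period doubling maps \cite{GvST2,CLM}, and dissipative maps with other unimodal combinatorics \cite{Ha}, which have positive entropy. In the area-preserving case there is the period doubling fixed point of Eckmann, Koch and Wittwer \cite{EKW}. The infinitely renormalizable maps near it have horseshoes \cite{GJ1} and invariant Cantor sets \cite{GJ2}, and these Cantor sets are rigid \cite{GJM}.

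Some topological obstructions do exist. Gambaudo, Sullivan and Tresser \cite{GST} proved that the average linking numbers of a $C^1$ cascade converge. Moreira \cite{Mo} found further restrictions for area-contracting maps with bounded geometry. Crovisier, Pujals and Tresser \cite{CPT} showed that the cascades of a mildly dissipative map with zero entropy eventually consist of doublings. Without dissipation, we know of no earlier example even of a $C^3$ diffeomorphism of the disk whose periods are exactly the powers of three.

In this paper we prove that every sequence of relative periods occurs for a $C^\infty$ diffeomorphism with zero entropy. We also prove that every cascade built from finitely many braids occurs for a $C^\infty$ area-preserving diffeomorphism.

The construction rests on three observations about commutators of a vertical and a horizontal shear, which we call \emph{letters}. First, an area-preserving map is a product of few letters, up to a very small error. Second, a letter in a tiny square is obtained from five $C^k$-small maps by conjugating them with the flow near a saddle. Third, copies of a letter placed on a grid form a single letter. Hence one short product of letters can create saddles at many places at once. These saddles make a much longer product available at a deeper level of the cascade, and the process can be repeated.

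Several ingredients have predecessors. Approximation of symplectic maps by compositions of shears is due to Turaev \cite{Tu} and Berger and Turaev \cite{BT}. Berger, Gourmelon and Helfter \cite{BGH} realize prescribed maps as renormalizations of maps close to the identity, with a period that is not prescribed. The use of commutators to localize supports, and of disjoint supports to treat many maps at once, is familiar from the study of distortion elements \cite{CF,Av}. We describe the Cantor set by contracting presentation functions, as is done in \cite{CLM} and, for area-preserving maps, in \cite{GJ2}.

\section{Cascades and their topological models}

Let $Q=[-1,1]^2$. Let $\cD$ be the group of $C^\infty$ diffeomorphisms of $\R^2$ supported in the interior of $Q$, and let $\cG\subset\cD$ be the area-preserving subgroup. Their elements are diffeomorphisms of any disk containing $Q$.

A \emph{homothety} of ratio $\sigma>0$ is a map $e(z)=z_0+\sigma z$. The linear one is denoted simply by $\sigma$. We write $e_*g=e\circ g\circ e^{-1}$.

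\begin{definition}
A \emph{move} is a triple $(G,q,\rho)$, where $G\in\cD$ is supported in $\frac12Q$, $q\ge2$ and $\rho>0$, such that $G^q=\id$ on $\rho Q$, and the \emph{presentation functions}
$$\psi_l=G^l\circ\rho:\ Q\to\R^2,\qquad l\in\Z/q\Z,$$
are $\frac12$-Lipschitz and have disjoint images.
\end{definition}

These images contain no fixed points of $G$, so they lie in $\frac12Q$.

Given moves $(G_n,q_n,\rho_n)$, $n\ge0$, with presentation functions $\psi_{n,l}$, set
$$s_n=\rho_0\cdots\rho_{n-1},\qquad P_n=q_0\cdots q_{n-1},\qquad F_{n+1}=(s_n)_*G_n\circ F_n,$$
where $s_0=P_0=1$ and $F_0=\id$. Thus $G_n$ is applied each time an orbit arrives in $s_nQ$. By induction, $(F_n,P_n,s_n)$ is a move for $n\ge1$, with presentation functions
\begin{equation}\label{digits}
F_n^l\circ s_n=\psi_{0,l_0}\circ\cdots\circ\psi_{n-1,l_{n-1}},\qquad l=\sum_j l_jP_j,\quad 0\le l_j<q_j.
\end{equation}
We call it the \emph{composite} of the first $n$ moves. Let $\cB_n$ be the union of the images of the maps (\ref{digits}), and let $\cB_0=Q$.

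For $m>n$ the maps $F_m$ and $F_n$ differ only on one disk of $\cB_n$, which both send onto $s_nQ$. The diameters of these disks tend to zero. Hence $F_n$ and $F_n^{-1}$ converge uniformly. The homeomorphism $F=\lim F_n$ is the \emph{model} of the cascade. It is infinitely renormalizable with relative periods $q_n$: it permutes the $P_n$ disks of $\cB_n$ cyclically.

\begin{lemma}\label{model}
The set $\cC_F=\bigcap\cB_n$ is a Cantor set, on which $F$ is conjugate to the adding machine on $\varprojlim\Z/P_n\Z$. The periods of $F$ in $\cB_n\setminus\cB_{n+1}$ are $P_n$ times the periods of $G_n$ in $Q\setminus\bigcup_l\psi_{n,l}(Q)$. Moreover,
$$h_{\rm top}(F)=\sup_n\ h_{\rm top}(G_n)/P_n.$$
\end{lemma}

\begin{proof}
The first claim follows from (\ref{digits}). On $Q\setminus\bigcup_l\psi_{n,l}(Q)$ we have $F^{P_n}\circ s_n=s_n\circ G_n$, so $\cB_n\setminus\cB_{n+1}$ is a tower of height $P_n$ over this restriction of $G_n$. This gives the periods. An ergodic measure of $F$ in $Q$ is carried by one of these towers or by $\cC_F$. The adding machine has zero entropy, and so has $G_n$ on $\bigcup_l\psi_{n,l}(Q)$. The variational principle gives the last claim.
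\end{proof}

\begin{definition}
A move is \emph{rigid} if $G$ is the time-one map of a time-dependent Hamiltonian supported in $\frac12Q$, all $\psi_l$ are homotheties, and two of the squares $\psi_l(Q)$ have disjoint projections on each coordinate axis.
\end{definition}

\begin{remark}\label{braids}
Every braid whose permutation contains a cycle of length $q\ge2$ is represented by a rigid move. Realize the braid by a motion of points in the interior of $\frac12Q$. Choose base points with distinct abscissas and distinct ordinates, with one point of the cycle at the origin. Cutting off linear Hamiltonians near the moving points gives an isotopy that translates a neighborhood of each point. Now take $\rho$ small. The periodic orbits of the model then form the iterated cablings of the chosen braids.
\end{remark}

\section{Statement of results}

\begin{mainthm}\label{MT1}
Let $F$ be the model of any sequence of moves taken from a finite set of rigid moves. Then $F$ is conjugate, by a homeomorphism supported in $Q$, to a $C^\infty$ area-preserving diffeomorphism $f\in\cG$.
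\end{mainthm}

By Remark \ref{braids}, this realizes every cascade obtained by cabling with braids from a finite list.

\begin{mainthm}\label{MT2}
Let $q_n\ge2$, $n\ge0$, be arbitrary integers, and let $P_n=q_0\cdots q_{n-1}$. There is a $C^\infty$ diffeomorphism $f\in\cD$ with the following properties.
\begin{itemize}
\item[1)] The topological entropy of $f$ is zero.
\item[2)] The map $f$ is infinitely renormalizable with relative periods $q_n$. The nested cycles of disks shrink to a Cantor set $\cC_f$, on which $f$ is conjugate to the adding machine.
\item[3)] The set of periods of $f$ is exactly $\{P_n:n\ge0\}$.
\end{itemize}
If $\log q_n=O(\log P_n)$, and in particular if the sequence $q_n$ is bounded, then there is also an area-preserving $f\in\cG$ that satisfies 1) and 2).
\end{mainthm}

The construction also shows that the rigidity found near the fixed point of \cite{EKW} does not follow from smoothness, preservation of area and combinatorics alone.

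\begin{corollary}\label{nonrigid}
For every $\alpha\in(0,1]$ there are $f,\tilde f\in\cG$ with zero entropy, realizing the same period doubling cascade of braids, such that no conjugacy $\cC_f\to\cC_{\tilde f}$ is $\alpha$-H\"older.
\end{corollary}

\section{Some notation and definitions}

We write $\|\cdot\|_j$ for the $C^j$ norm, and $|g|_j=\|g-\id\|_j$. The Hamiltonian vector field of $h$ is $X_h=(-\partial_yh,\partial_xh)$. If $e$ is a homothety of ratio $\sigma\le1$, then
\begin{equation}\label{scale}
|e_*g|_j\le\sigma^{1-j}|g|_j,\qquad \Lip(e_*g)=\Lip(g).
\end{equation}

We use the following standard estimate. If $\vartheta=\sum_i|g_i|_{j+1}$ is small, then $g=g_n\circ\cdots\circ g_1$ satisfies
\begin{equation}\label{compose}
|g^{\pm1}|_{j+1}\le C\vartheta,\qquad \Big\|g-\id-\sum_i(g_i-\id)\Big\|_j\le C\vartheta^2,
\end{equation}
with constants that depend on $j$ but not on $n$. It follows by induction from the bounds $\|u\circ g\|_{j+1}\le C\|u\|_{j+1}$ and $\|u\circ g-u\|_j\le C\|u\|_{j+1}|g|_j$, which hold when $|g|_{j+1}\le1$.

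A \emph{word} is a finite sequence $(w_1,\ldots,w_n)$ in $\cD$. Its \emph{partial products} are the maps $w_t\circ\cdots\circ w_1$, $0\le t\le n$. The last one is its \emph{product}.

\begin{definition}
Let $a,b$ be smooth functions supported in $(-1,1)$, with $|a'|,|b'|\le1$. Suppose that both supports are at distance greater than $2\max(\|a\|_0,\|b\|_0)$ from $\pm1$. Put
$$V_a(x,y)=(x,y+a(x)),\qquad W_b(x,y)=(x+b(y),y).$$
The map $[a,b]=V_aW_bV_a^{-1}W_b^{-1}$ is called a \emph{letter}. Its \emph{$j$-size} is $\max(\|a\|_j,\|b\|_j)$.
\end{definition}

Explicitly, $[a,b](x,y)=(x_2,y_2)$, where
\begin{equation}\label{letter}
x_1=x-b(y),\quad y_1=y-a(x_1),\quad x_2=x_1+b(y_1),\quad y_2=y_1+a(x_2).
\end{equation}
The point $(x,y)$ is fixed if ${\rm dist}(x,\supp a)>\|b\|_0$ or ${\rm dist}(y,\supp b)>\|a\|_0$. In particular, letters belong to $\cG$.

Let $I_1,\ldots,I_N$ and $J_1,\ldots,J_N$ be two families of disjoint open intervals in $(-1,1)$, all of length $2d$. For $g\in\cD$, let $g^\sharp$ be the product of the $N^2$ homothetic copies of $g$ in the \emph{cells} $I_s\times J_t$. The map $g\mapsto g^\sharp$ is a homomorphism, and it satisfies (\ref{scale}) with $\sigma=d$.

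\begin{lemma}\label{copy}
If $c$ is a letter, then $c^\sharp$ is a letter. Its $j$-size is at most $d^{1-j}$ times that of $c$.
\end{lemma}

\begin{proof}
Let $c=[a,b]$, and let $\bar x_s$, $\bar y_t$ be the midpoints of the intervals. Put
$$a^\sharp(x)=\sum_sd\,a\Big(\frac{x-\bar x_s}{d}\Big),\qquad b^\sharp(y)=\sum_td\,b\Big(\frac{y-\bar y_t}{d}\Big).$$
These functions define a letter of the stated size, which fixes every point outside the cells. For $(x,y)\in I_s\times J_t$, the coordinates in (\ref{letter}) move by at most $2d\max(\|a\|_0,\|b\|_0)$. They therefore meet the support of no summand other than those with indices $s$ and $t$. So $[a^\sharp,b^\sharp]$ agrees with the copy of $c$ on this cell.
\end{proof}

The case $N=1$ shows that $\sigma_*c$ is a letter for $\sigma\le1$.

\section{Area-preserving maps as products of letters}

In the next lemma it is essential that the bound on the number of factors does not depend on the order $K$ of the approximation.

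\begin{lemma}\label{factor}
For every integer $K\ge2$ there is $m(K)\ge K$ such that the following holds for all sufficiently small $\eta$. If $g\in\cG$ is supported in $\frac12Q$ and $|g|_{m(K)}\le\eta$, then
$$g=Z\circ c_n\circ\cdots\circ c_1,\qquad n+1\le1/\eta,$$
where the $c_i$ are letters of $K$-size at most $1$, and the remainder $Z\in\cG$ satisfies $|Z|_K\le\eta^K$. All factors are supported in $\frac34Q$, and all partial products are $2$-Lipschitz.
\end{lemma}

\begin{proof}
\noindent{\it\underline{Step (1)}}. Fix $j\ge2$, $\beta>0$ and $\frac12\le u<u'\le\frac34$, and let $m\ge2j+10+3/\beta$. Suppose that $g\in\cG$ is supported in $uQ$ and $|g|_m\le\eta$, with $\eta$ small. We claim that $g=g'c_n\cdots c_1$, where all factors are supported in $u'Q$, the $c_i$ are letters of $j$-size at most $1$, and
\begin{equation}\label{newton}
n\le\eta^{-\beta},\qquad\sum_i|c_i|_{j+1}\le C\eta,\qquad|g'|_j\le\eta^{5/4}.
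\end{equation}

Write $g-\id=(g_1,g_2)$. Since $\det Dg=1$, we have $\partial_xg_1+\partial_yg_2=O(\eta^2)$ in $C^{m-1}$. The function $h_0(x,y)=\int_{-1}^xg_2(t,y)\,dt$ therefore satisfies $X_{h_0}=g-\id+O(\eta^2)$. It vanishes for $x\le-u$ and for $|y|\ge u$. For $x\ge u$ it depends only on $y$ and has derivative $O(\eta^2)$, so it is $O(\eta^2)$ in $C^m$ there.

Let $\chi$ be supported in $(-u',u')$ and equal to $1$ on $[-u,u]$. Put $h=\chi(x)h_0$. Then
$$\|h\|_m\le C\eta,\qquad\|g-\id-X_h\|_j\le C\eta^2.$$

Let $\tilde\chi$ be supported in $(-u',u')$ and equal to $1$ on $\supp\chi$. Expand $h$ in a real Fourier series on $Q$, and multiply by $\tilde\chi(x)\tilde\chi(y)$. This gives
$$h(x,y)=\sum_{\nu\in\Z^2}h_\nu\,\tau_{\nu_1}(x)\,\tau_{\nu_2}(y),\qquad|h_\nu|\le C\eta(1+|\nu|)^{-m},$$
where $\tau_i(x)$ is $\tilde\chi(x)\cos\pi ix$ for $i\ge0$ and $\tilde\chi(x)\sin\pi ix$ for $i<0$. Keep the terms with $|\nu|\le\eta^{-\beta/3}$. There are at most $\eta^{-\beta}$ of them. The sum of the others is $O(\eta^2)$ in $C^{j+1}$.

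Put $a_\nu=|h_\nu|^{1/2}\tau_{\nu_1}$ and $b_\nu={\rm sign}(h_\nu)|h_\nu|^{1/2}\tau_{\nu_2}$. For small $\eta$ these define letters $c_\nu$ supported in $u'Q$. Their $(j+2)$-sizes $\epsilon_\nu$ satisfy
$$\sum_\nu\epsilon_\nu\le C\eta^{1/2}\sum_\nu(1+|\nu|)^{j+2-m/2}\le C\eta^{1/2}.$$
Taylor's formula in (\ref{letter}) gives $|c_\nu|_{j+1}\le C\epsilon_\nu^2$ and, in $C^j$,
$$c_\nu-\id=\big(-a_\nu(x)b_\nu'(y),\ a_\nu'(x)b_\nu(y)\big)+O(\epsilon_\nu^3)=X_{a_\nu(x)b_\nu(y)}+O(\epsilon_\nu^3).$$
By (\ref{compose}), the product $\Gamma$ of the retained letters satisfies $\|g-\Gamma\|_j\le C\eta^{3/2}$. Hence $g'=g\circ\Gamma^{-1}=\id+(g-\Gamma)\circ\Gamma^{-1}$ satisfies (\ref{newton}).

\medskip
\noindent{\it\underline{Step (2)}}. Choose $p$ with $(5/4)^p\ge K$, and put $\beta=\frac12(4/5)^p$. Apply Step (1) $p$ times, each time to the previous remainder, with $\eta,\eta^{5/4},\eta^{(5/4)^2},\ldots$ in place of $\eta$. Let $u$ increase from $\frac12$ to $\frac34$ in $p$ equal steps. The orders of differentiability are chosen backwards, starting from $j=K$ in the last application. This determines $m(K)$.

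Each application produces at most $\eta^{-1/2}$ letters, and $p\eta^{-1/2}+1\le1/\eta$. By (\ref{compose}) and (\ref{newton}), all partial products are $C\eta$-close to the identity in $C^1$.
\end{proof}

\section{Amplification by a saddle}

Put $y_0=1/100$. Fix a smooth odd function $v$ with $|v'|\le1$, such that $v(y)=y$ on $[0,y_0]$, $v=0$ on $[\frac18,\infty)$, and $v$ is positive with a single critical point on $(0,\frac18)$. Let $A_t\in\cG$ be the flow of the Hamiltonian $v(x)v(y)$:
$$\dot x=-v(x)v'(y),\qquad\dot y=v'(x)v(y).$$
It is supported in $\frac18Q$. The reflection $(x,y)\mapsto(y,x)$ conjugates $A_t$ to $A_{-t}$.

\begin{lemma}\label{growth}
For every $\theta>0$ there is $C$ such that $\Lip(A_t)\le Ce^{(1+\theta)|t|}$ for all $t$.
\end{lemma}

\begin{proof}
For a smooth flow on a compact invariant set, $\lim_{t\to\infty}t^{-1}\log\max\|DA_t\|$ is the supremum of the top Lyapunov exponents of the ergodic invariant measures \cite{Sch}. If such a measure is not carried by an equilibrium, the direction of the flow has exponent zero. The other exponent is then zero as well, since area is preserved.

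At an equilibrium, the square of each eigenvalue of the linearized field is
$$\big(v'(x)v'(y)\big)^2-(vv'')(x)\,(vv'')(y).$$
If $v(x)v(y)=0$, this lies in $[0,1]$. Otherwise $v'(x)=v'(y)=0$. Since $vv''\le0$ at the critical points of $v$, the expression is then nonpositive. So all exponents are at most $1$. Negative times follow by symmetry.
\end{proof}

\begin{prop}\label{amplify}
For every $j\ge2$ there is $\varepsilon_j\in(0,1)$ such that for every sufficiently small $\sigma$ there is $T\in(0,\log(1/\sigma))$ with the following property. For each letter $c$ of $j$-size at most $\sigma^{-1/2}$ there are $S_1,\ldots,S_5\in\cG$, supported in $\frac12Q$, with $|S_i|_j\le\sigma$, such that
\begin{equation}\label{amp}
\sigma_*c=S_5\,(A_TS_4A_{-T})\,(A_{-T}S_3A_T)\,(A_TS_2A_{-T})\,(A_{-T}S_1A_T).
\end{equation}
Read the right-hand side from the right, and stop after any factor or at any moment of one of the flows. The resulting map has Lipschitz constant at most $\sigma^{\varepsilon_j-1}$. For the trivial letter $[0,0]$ all $S_i$ are the identity.
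\end{prop}

\begin{proof}
Let $c=[a,b]$. Below, $C$ depends only on $j$. Put
$$\theta=\frac1{4j+4},\qquad\omega=\sigma^\theta,\qquad\lambda=e^T=\frac\omega\sigma,\qquad\tilde a(x)=\frac\sigma\lambda\,a\Big(\frac x\omega\Big).$$
Then $\|\tilde a\|_j\le\sigma^{3/2}\omega^{-j-1}=\sigma^{5/4}$. Fix a function $\chi$ supported in $\frac12Q$ and equal to $1$ on $\frac14Q$. Let $S$ be the time-one map of the Hamiltonian $\chi(x,y)\int_0^x\tilde a$. Then $|S^{\pm1}|_j\le C\sigma^{5/4}$, and $S^{\pm1}=V_{\pm\tilde a}$ on $\frac15Q$.

Let $S'$ be constructed in the same way from $b$, with the two coordinates exchanged. Define
$$\hat V=A_TSA_{-T},\qquad\hat W=A_{-T}S'A_T.$$
Outside $\frac17Q$ we have $\hat V^{\pm1}=S^{\pm1}$ and $\hat W^{\pm1}=S'^{\pm1}$.

\medskip
\noindent{\it\underline{Step (1)}}. We compute $\hat V$ in $\frac15Q$. Let $\phi_t$ be the flow of $\dot y=v(y)$, so that $\phi_t'(y)=\exp\int_0^tv'(\phi_s(y))\,ds$. The set $\{v'\le-\theta/2\}$ is compact and contains no zero of $v$. Every orbit therefore spends a bounded time in it. Hence, for $0\le t\le T$,
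$$\mu\le\phi_t'\le e^t,\qquad\text{where }\mu=\sigma^{\theta/2}/C.$$
For small $\sigma$ we have $\omega/\mu\le y_0/2$. So the strip $\Sigma=\{|x|\le\omega\}$ stays in $\{|x|\le y_0/2\}$ up to time $T$, and there $v(x)=x$. Writing $\phi=\phi_T$, we get
$$A_T(x,y)=\big(x/\phi'(y),\ \phi(y)\big)\qquad\text{on }\Sigma.$$

In $\frac15Q$ the map $\hat V$ is the identity off $A_T(\Sigma)$. At a point $(X,Y)=A_T(x,y)$ of $A_T(\Sigma)\cap\frac15Q$ it is given by
\begin{equation}\label{hatV}
\hat V(X,Y)=\big(Xe^{-\kappa},\ \phi(y+\Delta)\big),
\end{equation}
where $\Delta=\tilde a(x)$, $\kappa=\ell(y+\Delta)-\ell(y)$ and $\ell=\log\phi'$.

Since $\phi(y)=\lambda y$ for $|y|\le y_0/\lambda$, we have
\begin{equation}\label{neck}
A_T(\Sigma)\cap\{|Y|\le y_0\}=[-\sigma,\sigma]\times[-y_0,y_0].
\end{equation}
Moreover, on $\frac{y_0}2Q$ the map $\hat V$ is the shear $(X,Y)\mapsto(X,Y+\sigma a(X/\sigma))$. The same statements hold for $\hat V^{-1}$, with $-a$ in place of $a$, and symmetrically for $\hat W^{\pm1}$.

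\medskip
\noindent{\it\underline{Step (2)}}. We prove (\ref{amp}). Let $\Omega=\supp\hat V\cap\supp\hat W$. The commutator $\Gamma=\hat V\hat W\hat V^{-1}\hat W^{-1}$ fixes every point $z$ outside $\Omega\cup\hat V(\Omega)\cup\hat W(\Omega)$. Indeed, if such a $z$ lies in the support of one of the two maps, then the other map fixes both $z$ and its preimage under the first.

In the interior of $\frac15Q$, the support of $\hat V$ lies in $\{|X|\le y_0/2\}$ and that of $\hat W$ lies in $\{|Y|\le y_0/2\}$. By (\ref{neck}) and its symmetric version, the part of $\Omega$ in this square lies in $\sigma Q$. Consequently $\Gamma$ is the identity on $\frac16Q\setminus2\sigma Q$.

On $2\sigma Q$ all four factors of $\Gamma$ act as shears, so $\Gamma=\sigma_*c$ there. Outside $\frac16Q$ the map $\Gamma$ is the commutator of $S$ and $S'$. Thus $R=\Gamma\circ(\sigma_*c)^{-1}\in\cG$ is supported in $\frac12Q$ and satisfies $|R^{\pm1}|_j\le C\sigma^{5/4}$. Formula (\ref{amp}) holds with
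$$(S_1,\ldots,S_5)=(S'^{-1},\,S^{-1},\,S',\,S,\,R^{-1}).$$

\medskip
\noindent{\it\underline{Step (3)}}. We show that $\hat V^{\pm1}$ and $\hat W^{\pm1}$ are $C$-Lipschitz. It suffices to bound the derivative of (\ref{hatV}). Differentiating $\log\phi_t'=\int_0^tv'(\phi_s)\,ds$ twice gives $|\ell'|\le C\lambda$ and $|\ell''|\le C\lambda^2$. Also $|\Delta|\le\sigma/\lambda$ and $|\tilde a'|\le\lambda^{-2}$.

Let $\nabla$ denote the gradient in $(X,Y)$. From $y=\phi^{-1}(Y)$ and $x=X\phi'(y)$ we obtain
$$|\nabla y|=\frac1{\phi'(y)}\le\frac1\mu,\qquad|\nabla x|\le\lambda+\frac{C\lambda\omega}\mu\le C\lambda,\qquad|\nabla\Delta|\le\frac C\lambda.$$
It follows that $|\kappa|\le C\sigma$ and
$$|\nabla\kappa|\le C\lambda^2|\Delta|\,|\nabla y|+C\lambda|\nabla\Delta|\le C\omega/\mu+C\le C.$$
This bounds the gradient of the first component of (\ref{hatV}). The gradient of the second is at most $\phi'(y+\Delta)(|\nabla y|+|\nabla\Delta|)\le e^\kappa+C$.

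A map obtained by stopping in (\ref{amp}) before $S_5$ has the form $A_t\circ\Gamma'$. Here $|t|\le T$, and $\Gamma'$ is a product of at most four of the maps $\hat V^{\pm1},\hat W^{\pm1}$. By Lemma \ref{growth} its Lipschitz constant is at most $C\lambda^{1+\theta}=C\sigma^{\theta^2-1}$. The full product is $C$-Lipschitz. We may therefore take $\varepsilon_j=\theta^2/2$.
\end{proof}

\section{A word for a block of moves}

To apply Proposition \ref{amplify} in many squares at once, we need these squares to lie on a grid that is not too fine. Fix an integer $D\ge2$.

\begin{definition}
A move $(G,q,\rho)$ is \emph{$D$-spread} if the following holds for every integer $M$ with $2\le M\le\max(2,\rho^{-1/D})$. There are $M$ presentation functions that are homotheties of ratio $\rho$, and whose images have projections on each axis at mutual distance at least $M^{-D}$.
\end{definition}

This property persists when $D$ increases. A rigid move is $D$-spread for all large $D$, since then only $M=2$ has to be considered.

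\begin{lemma}\label{targets}
Let $(G,p,\rho)$ be a composite of $D$-spread moves, and let $N\ge2$ be an integer with $N^{2D}\le1/\rho$. Then there are $N$ presentation functions of the composite that are homotheties of ratio $\rho$, and whose images have projections on each axis at mutual distance at least $N^{-3D}$.
\end{lemma}

\begin{proof}
Let $M_n=\lfloor\max(2,\rho_n^{-1/D})\rfloor$. Then $\rho_n\ge M_n^{-2D}$, so $\prod M_n\ge N$. Let $u$ be the first index with $M_0\cdots M_u\ge N$. In (\ref{digits}), use $M_n$ separated homotheties at each level $n<u$, use $\min(M_u,N)$ of them at level $u$, and use $\psi_{n,0}$ for $n>u$.

This gives at least $N$ compositions. Two of them that first differ at level $n\le u$ have projections separated by at least
$$\rho_0\cdots\rho_{n-1}N^{-D}\ge(M_0\cdots M_{u-1})^{-2D}N^{-D}\ge N^{-3D}.\qedhere$$
\end{proof}

For an integer $k\ge2$ define, in this order,
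\begin{equation}\label{constants}
\begin{gathered}
L=(k+3)^2,\qquad\gamma_k=\frac1{20DLk},\qquad K=\frac{10Lk}{\gamma_k},\\
j=m(K),\qquad\delta_k=\tfrac12\min(\varepsilon_j,\varepsilon_k).
\end{gathered}
\end{equation}
These numbers depend only on $k$ and $D$. After they have been chosen, fix any family $\cH_k$ of time-dependent Hamiltonians, supported in $\frac12Q$ and bounded in every $C^m$ norm.

\begin{definition}
Let $0<r<1$. An element $g\in\cD$ is \emph{$(k,r)$-small} if $|g|_k\le r^k$. A \emph{$(k,r)$-word} is a word with at most $r^{-\gamma_k}$ factors, each of which is either $(k,r)$-small or a letter of $k$-size at most $r^{-1/4}$.
\end{definition}

Every $(k+1,r)$-word is a $(k,r)$-word.

\begin{definition}
Consider finitely many $D$-spread moves $(G_n,q_n,\rho_n)$, $n=0,1,\ldots$, with composite $(G,p,\rho)$. Put $\sigma_n=\rho_0\cdots\rho_{n-1}$. These moves form a \emph{$k$-block at scale $r$} if
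\begin{itemize}
\item[(B1)] $r^L\le r\rho\le r^{k+2}$;
\item[(B2)] $G_n=Z_n\circ\Phi_n$, where $\Phi_n$ is the time-one map of an element of $\cH_k$, and $|Z_n|_k\le(r\sigma_n)^k$;
\item[(B3)] the presentation functions of $G_n$ are $\rho_n^{1-\delta_k}$-Lipschitz.
\end{itemize}
\end{definition}

The next proposition is the inductive step of the construction. It writes $G$ as a word in which six small changes insert an arbitrary word of the next scale.

\begin{prop}\label{block}
There is $r(k)>0$ such that for every $k$-block at a scale $r\le r(k)$ there is a $(k,r)$-word $w$ with product $G$ and with the following property. Six of its factors, called \emph{slots}, are the identity. For every $(k,r\rho)$-word $(w_1',\ldots,w_{n'}')$, the slots can be replaced by $(k,r)$-small maps so that the resulting word $\tilde w$ satisfies:
\begin{itemize}
\item[1)] its product is $\big(\prod_s(\psi_{l_s})_*w_s'\big)\circ G$, where $1\le l_1<\cdots<l_{n'}\le p$ and the presentation functions $\psi_{l_s}$ of $G$ are homotheties of ratio $\rho$;
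\item[2)] $\Lip(U\circ\psi_l)\le\frac12$ for every partial product $U$ of $\tilde w$ and every $l$;
\item[3)] all its factors are supported in $\frac34Q$.
\end{itemize}
If all $Z_n$ preserve area, so do the factors of $w$. If all $w'_s$ preserve area, so do the maps placed in the slots.
\end{prop}

\begin{proof}
We use the constants (\ref{constants}), and put $\eta=r^{\gamma_k/10}$ and $\delta=\delta_k$. Below, $C$ depends only on $k$, $D$ and $\cH_k$, and $r$ is small in terms of these. By (B1), both $\log(1/\rho)$ and the number of moves are at most $C\log(1/r)$.

We have $\eta^K=r^{Lk}\le(r\rho)^k$. Hence, if $|Z|_k\le\eta^K$ and $e$ is a homothety of $Q$ into itself with ratio in $[\rho,1]$, then
\begin{equation}\label{remainder}
|e_*Z|_k\le\rho^{1-k}(r\rho)^k\le r^k.
\end{equation}

Consider the right-hand side of (\ref{amp}) with $T\le\log(1/\rho)$. Cut its flows into at most $C\eta^{-1}\log(1/r)$ pieces, each $\eta$-close to the identity in $C^j$. Apply Lemma \ref{factor} of order $K$ to each piece. We call this \emph{expanding the flows}. It produces at most $C\eta^{-2}\log(1/r)$ factors.

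\medskip
\noindent{\it\underline{Step (1)}}. We write $G$ as a word. Cut the isotopy of $\Phi_n$ into at most $C/\eta$ pieces, each $\eta$-close to the identity in $C^{m(j)}$. Apply Lemma \ref{factor} of order $j$ to each piece. This writes $\Phi_n$ as a product of at most $C\eta^{-2}$ remainders and letters of $j$-size at most $1$. Append $Z_n$, rescale by $\sigma_n$, and concatenate the resulting words in the order of $n$. The product is $G$.

The rescaled remainders are $(k,r)$-small by (\ref{remainder}). So is $(\sigma_n)_*Z_n$, by (B2) and (\ref{scale}). If $\sigma_n\ge\eta$, a rescaled letter $(\sigma_n)_*c$ has $k$-size at most $\eta^{-k}\le r^{-1/4}$, and we keep it.

If $\sigma_n<\eta$, we replace $(\sigma_n)_*c$ by the right-hand side of (\ref{amp}), taken with order $j$ and $\sigma=\sigma_n$. We expand the flows. We also apply Lemma \ref{factor} of order $K$ to each $S_i$, which is allowed because $|S_i|_j\le\sigma_n<\eta$.

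All factors are now of the kinds permitted in a $(k,r)$-word. Their number is at most $C\eta^{-4}\log^2(1/r)$.

We check 2) for this part of the word. Let $G^{<n}$ be the composite of the first $n$ moves, with $G^{<0}=\id$. By (\ref{digits}), $G^{<n}\circ\psi_l$ is again a presentation function of $G$: only the first $n$ digits of $l$ change. By (B3) it is $\rho^{1-\delta}$-Lipschitz.

Every partial product has the form $U=U'\circ U''\circ G^{<n}$. Here $U''$ is the identity or a rescaled partial product of the word for $\Phi_n$, so $\Lip(U'')\le C$. The map $U'$ is the identity or a partial product of the word replacing one letter. By Lemma \ref{factor} and Proposition \ref{amplify}, $\Lip(U')\le2\sigma_n^{2\delta-1}\le2\rho^{2\delta-1}$. Therefore
\begin{equation}\label{contract}
\Lip(U\circ\psi_l)\le C\rho^{2\delta-1}\rho^{1-\delta}=C\rho^\delta\le\tfrac12.
\end{equation}

\medskip
\noindent{\it\underline{Step (2)}}. We append a word whose product is the identity. Put
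$$N=\lfloor(r\rho)^{-\gamma_k}\rfloor,\qquad d=\tfrac12N^{-3D},\qquad\sigma=\rho/d.$$
By (B1) we have $\rho\le r^{k+1}$ and $N\le r^{-L\gamma_k}$. Hence, for small $r$,
\begin{equation}\label{sizes}
N\ge2,\qquad N^{2D}\le1/\rho,\qquad d^{-k}\le2^kr^{-3/20}\le r^{-1/4},\qquad\sigma\le(r\rho)^{1/2}.
\end{equation}

Lemma \ref{targets} gives homotheties $\psi_{l_1},\ldots,\psi_{l_N}$, which we index by $1\le l_1<\cdots<l_N\le p$. Let $I_s$ and $J_s$ be the open intervals of length $2d$ centered at the two coordinates of $\psi_{l_s}(0)$. They define a grid as in Lemma \ref{copy}, with cells in $\frac34Q$. If $e_s$ is the homothety of $Q$ onto the closure of $I_s\times J_s$, then $\psi_{l_s}=e_s\circ\sigma$.

Take the right-hand side of (\ref{amp}), with order $k$, with this $\sigma$, and with all $S_i$ equal to the identity. Expand the flows, and apply $\sharp$ to every factor. The places of $S_1,\ldots,S_5$ are the first five slots. Add a sixth slot at the end.

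By Lemma \ref{copy} and (\ref{sizes}), each letter remains a single letter, of $k$-size at most $r^{-1/4}$. Since $d\ge\rho$, the remainders are $(k,r)$-small by (\ref{remainder}). Appending this word to the one from Step (1) gives $w$. Its product is $G$, and its length is at most
$$C\eta^{-4}\log^2(1/r)\le\eta^{-10}=r^{-\gamma_k}.$$

\medskip
\noindent{\it\underline{Step (3)}}. We fill the slots. A $(k,r\rho)$-word has length $n'\le N$. If $w_s'$ is not $(k,r\rho)$-small, it is a letter of $k$-size at most $(r\rho)^{-1/4}\le\sigma^{-1/2}$. Proposition \ref{amplify} then gives maps $S_1^s,\ldots,S_5^s$, and the time $T$ does not depend on $s$.

In slot $i\le5$ put the product of the maps $(e_s)_*S_i^s$ over these indices $s$. In the sixth slot put the product of the maps $(\psi_{l_s})_*w_s'$ over the remaining indices. Within each product the supports are disjoint. By (\ref{scale}), the $C^k$ distances to the identity are at most
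$$d^{1-k}\sigma=\rho\,d^{-k}\le r^k\qquad\text{and}\qquad\rho^{1-k}(r\rho)^k\le r^k,$$
respectively.

Every factor of the appended word preserves each cell and fixes the points outside the cells. In the cell $I_s\times J_s$ of a letter $w_s'$, the product is $(e_s)_*\sigma_*w_s'=(\psi_{l_s})_*w_s'$ by (\ref{amp}). In every other cell the flows cancel, and only the sixth slot contributes. This proves 1).

By Proposition \ref{amplify}, applied cell by cell, the partial products of the appended word are $C\rho^{2\delta-1}$-Lipschitz. Since $G\circ\psi_l=\psi_{l+1}$, estimate (\ref{contract}) holds again. This proves 2). Property 3) and the statements about area are clear from the construction.
\end{proof}

\section{The smooth map as a limit of finitely renormalizable maps}

Cut an infinite sequence of $D$-spread moves into consecutive nonempty finite groups, numbered $i=0,1,2,\ldots$. Let $(G^{(i)},p_i,\varrho_i)$ be the composite of the $i$-th group, with presentation functions $\psi_l^{(i)}$. Put $r_i=\varrho_0\cdots\varrho_{i-1}$ and $\Pi_i=p_0\cdots p_{i-1}$.

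\begin{prop}\label{limit}
Suppose that for each $i\ge1$ the $i$-th group is a $k_i$-block at scale $r_i$, where $r_i\le r(k_i)$, and $k_i$ is nondecreasing and tends to infinity. Then the model $F$ is conjugate to some $f\in\cD$ by a homeomorphism supported in $Q$. If all moves preserve area, then $f\in\cG$.
\end{prop}

\begin{proof}
\noindent{\it\underline{Step (1)}}. Let $w^i$ be the word given by Proposition \ref{block} for the $i$-th group. We will place its factors, in their order, at some of the times $1,\ldots,\Pi_i$. Let $w_t^i$ denote the factor placed at time $t$, or the identity if there is none. We construct maps $f_i\in\cD$ and embeddings $E_{i,t}:Q\to Q$, $0\le t\le\Pi_i$, such that:
\begin{itemize}
\item[(a)] $E_{i,0}=E_{i,\Pi_i}=r_i$, the pieces $B_{i,t}=E_{i,t}(Q)$, $0\le t<\Pi_i$, are disjoint, and $\Lip(E_{i,t})\le2^{-i}$;
\item[(b)] $f_i\circ E_{i,t-1}=E_{i,t}\circ w_t^i$ for $1\le t\le\Pi_i$;
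\item[(c)] $E_{i,t}$ is a homothety of ratio $r_i$ whenever a factor of $w^i$, possibly a slot, is placed at time $t$.
\end{itemize}

For $i=1$ take $E_{1,t}=\psi_t^{(0)}$. By Lemma \ref{targets}, at least $\lfloor r_1^{-\gamma_{k_1}}\rfloor$ of these maps are homotheties of ratio $r_1$. Place $w^1$ at such times, and put
$$f_1=\Big(\prod_t(E_{1,t})_*w_t^1\Big)\circ G^{(0)},$$
where the product is over the chosen times.

Suppose that $f_i$ has been constructed. The word $w^{i+1}$ is a $(k_i,r_{i+1})$-word. Proposition \ref{block} therefore fills the slots of $w^i$, giving a word $\tilde w^i$. Put
$$f_{i+1}=\varphi_i\circ f_i,\qquad\varphi_i=\prod_t(E_{i,t})_*\tilde w_t^i,$$
where the product is over the times of the six slots. By (c) and (\ref{scale}),
\begin{equation}\label{summable}
|\varphi_i|_{k_i}\le r_i^{1-k_i}r_i^{k_i}=r_i.
\end{equation}
Also $f_{i+1}\circ E_{i,t-1}=E_{i,t}\circ\tilde w_t^i$. Let $U_t=\tilde w_t^i\circ\cdots\circ\tilde w_1^i$, and define
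\begin{equation}\label{pieces}
E_{i+1,\,t+l\Pi_i}=E_{i,t}\circ U_t\circ\psi_l^{(i)},\qquad0\le t<\Pi_i,\quad0\le l<p_i,
\end{equation}
together with $E_{i+1,\Pi_{i+1}}=r_{i+1}$. The new pieces are disjoint and nested in the old ones. Property (a) follows from part 2) of Proposition \ref{block}.

If $u$ is not a multiple of $\Pi_i$, then $f_{i+1}\circ E_{i+1,u-1}=E_{i+1,u}$. If $u=l\Pi_i$, then $E_{i+1,u}=r_i\circ\psi_l^{(i)}$ and
$$f_{i+1}\circ E_{i+1,u-1}=r_i\circ U_{\Pi_i}\circ\psi_{l-1}^{(i)}.$$
By part 1), the right-hand side equals $E_{i+1,u}\circ g$, where $g$ is the $s$-th factor of $w^{i+1}$ if $l=l_s$, and $g=\id$ otherwise. Placing the $s$-th factor at time $l_s\Pi_i$ gives (b) and (c).

\medskip
\noindent{\it\underline{Step (2)}}. We have $\sum r_i<\infty$ and $k_i\to\infty$. By (\ref{summable}) and (\ref{compose}), the maps $f_i$ converge in $C^\infty$ to a diffeomorphism $f\in\cD$. It preserves area if all moves do.

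For $i'\ge i$, the map $\varphi_{i'}$ is supported in the interiors of the pieces $B_{i,t}$ and preserves each of them. So $f$ permutes these pieces cyclically, and agrees with $f_i$ off their interiors. Apply this with $i+1$ in place of $i$, and use part 1) of Proposition \ref{block}. We get
\begin{equation}\label{return}
f^{\Pi_i}\circ r_i=r_i\circ G^{(i)}=F^{\Pi_i}\circ r_i\qquad\text{on }Q\setminus\bigcup_l{\rm int}\,\psi_l^{(i)}(Q).
\end{equation}
For $i=0$ this follows from the definition of $f_1$.

\medskip
\noindent{\it\underline{Step (3)}}. Let $B_{i,t}^F=F^t(r_iQ)$. Put $H_0=\id$. Define $H_{i+1}$ to be $f^u\circ F^{-u}$ on $B_{i+1,u}^F$, $0\le u<\Pi_{i+1}$, and to be $H_i$ elsewhere.

Let $u=t+l\Pi_i$ with $0\le t<\Pi_i$, and let $z\in\partial(r_{i+1}Q)$. By (\ref{return}),
$$H_i(F^uz)=f^t(F^{l\Pi_i}z)=f^uz.$$
So $H_i$ and $H_{i+1}$ agree on the boundary of each disk $B_{i+1,u}^F$. By induction every $H_i$ is a homeomorphism, and $H_{i'}(B_{i,t}^F)=B_{i,t}$ for $i'\ge i$. The diameters of both families of pieces tend to zero. Hence $H_i$ and $H_i^{-1}$ converge uniformly, and $H=\lim H_i$ is a homeomorphism supported in $Q$.

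On the part of $\bigcup_tB_{i,t}^F$ outside $\bigcup_uB_{i+1,u}^F$ we have $H=H_i$. There $H\circ F=f\circ H$, by the definition of $H_i$ and (\ref{return}). These sets cover $Q\setminus\cC_F$, which is dense in $Q$. So $H$ is a conjugacy.
\end{proof}

In both applications the groups are formed by the same rule. Choose $k_1\ge2$, and end group $0$ at a scale $r_1\le r(k_1)$. For $i\ge1$, end group $i$ as soon as the scale is at most $r_i^{k_i+2}$. Then put $k_{i+1}=k_i+1$ if $r_{i+1}\le r(k_i+1)$, and $k_{i+1}=k_i$ otherwise. With this rule, $r_i\le r(k_i)$ and $k_i\to\infty$.

Suppose that every move of group $i\ge1$ satisfies
\begin{equation}\label{jump}
\rho_n\ge s_n^{k_i+2},
\end{equation}
where $s_n=\rho_0\cdots\rho_{n-1}$ is computed from the beginning of the whole sequence. Then $r_{i+1}\ge r_i^{(k_i+2)(k_i+3)}$, so (B1) holds.

\begin{proof}[Proof of Main Theorem \ref{MT1}]
Choose $D$ so that the finitely many moves are $D$-spread. Let every $\cH_k$ be the finite set of their Hamiltonians. Then (B2) holds with $Z_n=\id$. Property (B3) holds because the presentation functions are homotheties of ratio $\rho_n$. Take $r_1$ smaller than all $\rho_n$, so that (\ref{jump}) holds. Now apply Proposition \ref{limit}.
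\end{proof}

\section{Cascades with prescribed periods}

Main Theorem \ref{MT2} requires moves of every period, with uniform bounds. We use two families.

\medskip
\noindent{\it Rotations.} Let $z_*=(1,-1)/(10\sqrt2)$. The circle of radius $0.1$ about $z_*$ passes through the origin and is tangent to $(1,1)$ there. Let $z_l$ be the image of the origin under the rotation by $2\pi l/q$ about $z_*$.

Let $G'$ rotate each circle about $z_*$ by an angle that depends smoothly on the radius. We take this angle to be $2\pi/q$ for radii up to $0.16$, and $0$ for radii from $0.2$ on. The disks of radius $1/(10q)$ about the points $z_l$, $0\le l<q$, are disjoint. Let $\Theta$ be a product of twists of the same kind, supported in these disks, that rotates the disk of radius $1/(20q)$ about $z_l$ by $-2\pi l/q$. Put
$$G=\Theta G'\Theta^{-1},\qquad\rho=\frac1{100q}.$$
Then $\psi_l(z)=z_l+\rho z$. The vector $z_1-z_{-1}$ if $q\ge3$, or $z_1-z_0$ if $q=2$, is parallel to a diagonal and has length at least $0.4/q$. So this move is rigid.

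\medskip
\noindent{\it Tracks.} Fix an embedding $\Psi(\xi,u)$ of $(\R/\Z)\times[-3,3]$ into the interior of $\frac12Q$, with constant Jacobian and $\Psi(0,0)=0$. We require that for $|\xi|\le\frac18$ it is affine, with $\partial_\xi\Psi$ parallel to $(1,1)$. To obtain it, take normal coordinates along a smooth closed curve containing a long diagonal segment, and reparametrize the normal coordinate by area.

Fix smooth functions $\beta(\xi)$ and $\chi(u)$ with values in $[0,1]$. Assume that $\max\beta=1$ and $\beta=0$ for $|\xi|\le\frac18$, and that $\chi=1$ for $|u|\le1$ and $\chi=0$ for $|u|\ge2$. Given a small \emph{speed} $\tau$ and an integer $q\ge1/\tau$, choose $\kappa\in[0,1)$ such that
$$\int_0^1\frac{d\xi}{\tau(1-\kappa\beta(\xi))}=q.$$
This is possible because the integral increases from $1/\tau$ to infinity. Let $G$ be the time-one map of the vector field
$$\tau\,(1-\kappa\beta(\xi))\,\chi(u)\,\partial_\xi,$$
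transported by $\Psi$ and extended by zero. Every point with $|u|\le1$ has period exactly $q$, and
\begin{equation}\label{slow}
|G|_k\le C_k\tau,
\end{equation}
with $C_k$ independent of $q$ and $\tau$.

Fix $c_0\in(0,1)$ so that, with $\rho=c_0\tau$, the square $\rho Q$ lies in $\Psi\{|\xi|\le\tau/3,\ |u|\le1\}$. Its $q$ images are disjoint, because the arc $|\xi|\le\tau/3$ is crossed in time $2/3$. The derivative of a one-dimensional flow is the ratio of the final speed to the initial speed, and the speed is maximal on this arc. Hence
\begin{equation}\label{tracklip}
\Lip(\psi_l)\le C_0\,\rho,
\end{equation}
with $C_0$ depending only on $\Psi$. So $(G,q,\rho)$ is a move when $\tau$ is small. If $\tau=1/q$, then $\kappa=0$, and $G$ is the time-one map of $\tau$ times a fixed Hamiltonian supported in $\frac12Q$.

\begin{lemma}\label{uniform}
There are $D$ and $\tau_0>0$ such that all rotations, and all tracks of speed at most $\tau_0$, are $D$-spread moves.
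\end{lemma}

\begin{proof}
Consider the indices $0\le l\le q/10$ for a rotation, and $0\le l\le1/(10\tau)$ for a track. The corresponding $\psi_l$ are homotheties of ratio $\rho$. Their centers are equally spaced along a fixed arc that is nowhere horizontal or vertical. So there is an absolute constant $c>0$ such that, for $0\le l,l'\le c/\rho$, both coordinates of $\psi_l(0)-\psi_{l'}(0)$ have modulus at least $c\rho|l-l'|$.

Let $\rho$ be small and $2\le M\le\rho^{-1/2}$. The first $M$ nonnegative multiples of $\lfloor c/(\rho M)\rfloor$ give squares whose projections are separated by at least
$$\frac{c^2}{2M}-2\rho\ge\frac{c^2}{4M}\ge M^{-D},$$
provided $D$ is large. The finitely many remaining rotations are rigid, so they are $D$-spread after increasing $D$.
\end{proof}

For both families every orbit lies on an invariant circle or is a fixed point. So $h_{\rm top}(G)=0$.

Periods other than $1$ and $q$ occur only in the open transition annuli. These are $0.16<|z-z_*|<0.2$ for a rotation and $1<|u|<2$ for a track. A \emph{drift} is an element $Z\in\cD$ that is the identity off these annuli, and on them changes only the radial coordinate, by a map of that coordinate without fixed points. Drifts exist arbitrarily close to the identity in every $C^k$ norm.

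The move $Z\circ G$ has the same presentation functions as $G$. It has no recurrent points in the transition annuli. So all its recurrent points have period $1$ or $q$, and its entropy is zero.

\begin{proof}[Proof of Main Theorem \ref{MT2}]
Take $D$ from Lemma \ref{uniform}. This fixes the numbers $\delta_k$. By (\ref{tracklip}), there is $q(k)\ge1/\tau_0$ such that all tracks of speed at most $1/q(k)$ satisfy (B3). Rotations always satisfy (B3).

Let $\cH_k$ consist of zero, the Hamiltonians of the rotations with $q\le q(k)$, and the Hamiltonians of the tracks with $\tau=1/q$. Take $r(k)$ from Proposition \ref{block}, and decrease it so that
$$r(k)\le\min\Big\{\frac1{q(k)},\ \frac1{100},\ c_0,\ \frac1{2C_k}\Big\}.$$

We choose the moves one at a time, and form the groups by the rule of the previous section. In group $0$ we use rotations. Suppose that the $n$-th move belongs to group $i\ge1$, and write $k=k_i$. Then $s_n\le r(k)$. We use:
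\begin{itemize}
\item[(i)] the rotation of period $q_n$, if $q_n\le q(k)$;
\item[(ii)] the track of period $q_n$ and speed $1/q_n$, if $q(k)<q_n\le s_n^{-k-1}$;
\item[(iii)] the track of period $q_n$ and speed $s_n^{k+1}$, if $q_n>s_n^{-k-1}$.
\end{itemize}
We compose every move, including those of group $0$, with a sufficiently small drift.

In all three cases (B3) and (\ref{jump}) hold. In cases (i) and (ii), property (B2) holds with the drift as $Z_n$. In case (iii) we take $\Phi_n=\id$ and let $Z_n$ be the whole move. This is allowed because, by (\ref{slow}), the track is within $C_ks_n^{k+1}\le\frac12s_n^k$ of the identity in $C^k$.

By Proposition \ref{limit}, the model is conjugate to some $f\in\cD$. Each $G_n$ has zero entropy, has only the periods $1$ and $q_n$, and fixes $\partial Q$. Lemma \ref{model} now gives 1), 2) and 3).

Finally, suppose that $\log q_n=O(\log P_n)$. Choose $k_1$ so that $q_n\le P_n^{k_1}$ for all $n\ge1$, and omit the drifts. As long as case (iii) has not occurred, every ratio satisfies $\rho_m\le1/q_m$. Then $s_n\le1/P_n$, and so $q_n\le s_n^{-k_1}$. Hence case (iii) never occurs. All moves therefore preserve area, and $f\in\cG$.
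\end{proof}

\section{Absence of rigidity}

\begin{proof}[Proof of Corollary \ref{nonrigid}]
Let $(G,2,\tilde\rho)$ be the rotation of period $2$, so that $\tilde\rho=1/200$. Choose $0<\rho<\tilde\rho^{\,2/\alpha}$. Then $(G,2,\rho)$ is also a rigid move, and it represents the same braid. Let $f$ and $\tilde f$ be the maps constructed in Main Theorem \ref{MT1} from the two constant sequences. Both have zero entropy.

The origin belongs to $\cC_f$. For $n\ge0$, choose $i$ with $\Pi_i\le2^n<\Pi_{i+1}$, and put $l=2^n/\Pi_i$. By (\ref{pieces}) and (\ref{digits}),
\begin{equation}\label{close}
f^{2^n}(0)\in B_{i+1,2^n}=r_i\,\psi_l^{(i)}(Q)\subset\rho^nQ.
\end{equation}

Now consider the construction of $\tilde f$, and mark its objects with a tilde. The embedding $\tilde E_{i,t}$ is $1$-Lipschitz and has Jacobian $\tilde r_i^{\,2}$. So its derivative multiplies all lengths by at least $\tilde r_i^{\,2}$. By (\ref{pieces}) and part 3) of Proposition \ref{block}, the set $\cC_{\tilde f}\cap\tilde B_{i,t}$ lies in $\tilde E_{i,t}(\frac34Q)$. Its distance from the complement of $\tilde B_{i,t}$ is therefore at least $\tilde r_i^{\,2}/4$.

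Let $n$ be such that $2^{n+1}=\tilde\Pi_i$ for some $i$. For every $z\in\cC_{\tilde f}$, the points $z$ and $\tilde f^{2^n}(z)$ lie in different pieces $\tilde B_{i,t}$. Hence
$$|\tilde f^{2^n}(z)-z|\ge\tfrac14\,\tilde\rho^{\,2n+2}.$$
Suppose that a conjugacy $\cC_f\to\cC_{\tilde f}$ is $\alpha$-H\"older, and take for $z$ the image of the origin. Then (\ref{close}) gives $\tilde\rho^{\,2n}\le C\rho^{\alpha n}$ for infinitely many $n$. This contradicts the choice of $\rho$.
\end{proof}

\section{Some concluding remarks}

Main Theorem \ref{MT2} shows that smoothness and zero entropy together place no restriction on the relative periods of a cascade in the disk. In particular, the dissipation hypothesis in \cite{CPT} cannot be replaced by a differentiability hypothesis of any order, including $C^\infty$.

The area count that stops the classical surgery at $C^3$ assumes that the pieces stay round along their whole cycle, and that each level is inserted by a perturbation supported in its own pieces. Here the pieces are squares at some times and are strongly stretched at others. The perturbations are made at the latter times, on supports much larger than the pieces they are meant for.

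Three questions are not settled by our argument. The first is whether the condition $\log q_n=O(\log P_n)$ can be removed in the area-preserving case. The tracks of case (iii) accommodate a very long cycle by compressing area, and we have no conservative substitute for them. The second is to characterize the smooth cascades that involve infinitely many different braids, for which the obstruction of \cite{GST} is present. The third is whether a real-analytic diffeomorphism of the disk can have zero entropy and a period tripling cascade. Our construction depends on compact supports and says nothing about that case.

\end{document}
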